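# Cyclic decompositions of complete graphs into sparse graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $K_{2n+1}$ has a cyclic decomposition into copies of any large $D$-degenerate graph with $n$ edges and maximum degree at most $n/(\log n)^{CD}$, where $C$ is an absolute constant. This confirms, in a strong form, a conjecture of Ehard, Glock and Joos that extends the Ringel–Kotzig conjecture from trees to graphs of bounded degree. In particular, such a decomposition exists for every large graph of maximum degree at most $c\log n/\log\log n$, which is optimal up to a factor $O(\log\log n)$.

## 1. Introduction

We study which graphs $H$ with $n$ edges decompose the complete graph $K_{2n+1}$. Identify the vertices of $K_{2n+1}$ with $\mathbb Z_{2n+1}$. A *cyclic $H$-decomposition* is a partition of its edges into the $2n+1$ translates of one copy of $H$.

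Give the edge $uv$ the colour $\pm(u-v)$. There are $n$ colours, and the translates of a copy of $H$ form a decomposition exactly when this copy is rainbow. Equivalently, we ask for an injection $f\colon V(H)\to\mathbb Z_{2n+1}$ under which every colour appears exactly once. Such maps were introduced by Rosa [18] and are known as *$\rho$-labellings*; see [7] for a survey. Isolated vertices play no role, so we assume that $H$ has none.

Ringel conjectured in 1963 that every tree with $n$ edges decomposes $K_{2n+1}$, and Kotzig conjectured that it does so cyclically. For large $n$, Ringel's conjecture was proved for trees of bounded degree by Joos, Kim, Kühn and Osthus [11]. It was proved for all trees by Montgomery, Pokrovskiy and Sudakov [16], and independently by Keevash and Staden [13]. The proof in [16] also gives Kotzig's conjecture.

**Theorem 1.1** ([16]). *For large $n$ and every tree $T$ with $n$ edges, $K_{2n+1}$ has a cyclic $T$-decomposition.*

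Ehard, Glock and Joos [6] observed that the divisibility conditions behind this statement hold for every graph with $n$ edges, and proposed the following.

**Conjecture 1.2** ([6, Conjecture 2.1]). *For every $\Delta$ and all sufficiently large $n$, if $H$ has $n$ edges and maximum degree at most $\Delta$, then $K_{2n+1}$ has a cyclic $H$-decomposition.*

Their rainbow blow-up lemma gives an approximate version, in which a small proportion of the colours stays unused. We prove the conjecture, and allow the degree to grow almost as fast as it possibly can.

**Theorem 1.3.** *There is $c>0$ such that, for large $n$, if $H$ has $n$ edges and $\Delta(H)\le c\log n/\log\log n$, then $K_{2n+1}$ has a cyclic $H$-decomposition.*

The statement is false with $30\log n$ in place of $c\log n/\log\log n$ (Proposition 2.3).

More is known if the decomposition need not be cyclic. Allen, Böttcher, Hladký and Piguet [3] obtained approximate decompositions into graphs of bounded degeneracy and maximum degree $cn/\log n$. Exact versions were proved for such graphs with linearly many leaves [2], and for those with linearly many bare paths and some vertices of small odd degree [1]. For the related problem of harmonious labellings, Müyesser and Pokrovskiy [17] settled the case of large trees of bounded degree. All these exact results use leaves or paths of vertices of degree two. Our graphs need have neither.

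### 1.1. Main result

A graph is *$D$-degenerate* if its vertices can be ordered so that each has at most $D$ earlier neighbours. Theorem 1.3 is the case $D=\Delta(H)$ of our main result.

**Theorem 1.4.** *There is an absolute constant $C$ such that the following holds. If $H$ is a $D$-degenerate graph with $n\ge C$ edges and*
$$\Delta(H)\le \frac{n}{(\log n)^{CD}},$$
*then $K_{2n+1}$ has a cyclic $H$-decomposition.*

For fixed $D$, this allows almost linear maximum degree. We do not know whether the logarithmic factor is needed in that case. For trees it is not, by Theorem 1.1.

## 2. Applications

We give two consequences of Theorem 1.4, and then show that the degeneracy cannot be much larger.

### Minor-closed classes

Every proper minor-closed class has bounded degeneracy, so we obtain the following.

**Corollary 2.1.** *For every proper minor-closed class, such as the planar graphs, there is $C$ such that every member with $n\ge C$ edges and maximum degree at most $n/(\log n)^C$ has a $\rho$-labelling.*

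### Larger complete graphs

Several stronger labellings have been designed to decompose all the graphs $K_{2nk+1}$ at once [7, 18]. In our setting no extra assumption is needed, since Theorem 1.4 applies to the disjoint union of $k$ copies of $H$.

**Corollary 2.2.** *If $H$ is as in Theorem 1.4, then for every $k\ge1$ the graph $K_{2nk+1}$ has a translation-invariant decomposition into copies of $H$.*

### Optimality

The following uses the standard counting argument which shows that almost all graphs are not graceful (cf. [10]).

**Proposition 2.3.** *For large $n$, some graph with $n$ edges and maximum degree at most $30\log n$ has no $\rho$-labelling.*

*Proof.* Let $v=\lceil n/(2\log n)\rceil$ and $P=\binom v2$. There are $\binom Pn=((e+o(1))P/n)^n$ graphs on $[v]$ with $n$ edges, and almost all have maximum degree at most $30\log n$.

Each injection $[v]\to\mathbb Z_{2n+1}$ splits the $P$ pairs into $n$ colour classes. By the AM–GM inequality, it is a $\rho$-labelling of at most $(P/n)^n$ graphs. There are at most $e^{(1/2+o(1))n}$ injections, so almost all of the graphs have no $\rho$-labelling. $\square$

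## 3. Proof overview

Suppose that the neighbours of a vertex $x$ have been labelled. The colours that $x$ can use then form translates of a fixed set, its *tile*. As in [6], we label one independent set at a time by finding a hypergraph matching, and we split the colours randomly between these sets. This uses all but $n/\log^{O(1)}n$ colours.

To finish we need an absorber. We take $2d$ vertices of degree $d$ with disjoint neighbourhoods, and arrange their tiles as the rows and columns of a square array. Shifting rows and columns in opposite directions exchanges one prescribed colour for another and changes nothing else. This works whatever edges the neighbourhoods span. We combine such switches by Montgomery's distributive absorption [15], which is also used in [16].

However, $H$ may have only polylogarithmically many vertices with disjoint neighbourhoods, so the absorber is far smaller than the leftover. We bridge this gap by iterative absorption (see [9]), along geometrically shrinking intervals of colours.

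At each level we reserve some vertices of degree $d$. A *long* vertex has one neighbour with a widely spread random label, while its other neighbours have labels close to $0$. It can cover a leftover colour while using its other $d-1$ colours in the next interval. A matrix concentration inequality shows that these colours can be spread evenly, whatever the leftover is. A *short* vertex has all its neighbours close to $0$. We use short vertices to fill the colours reserved for the level almost completely, so that the leftover shrinks.

If nearly all edges of $H$ are isolated, there are almost no spare labels. This case needs a separate, simpler argument.

## 4. Preliminaries

### 4.1. Notation

From now on $H$ is $D$-degenerate with $n$ edges, $N:=2n+1$, $\ell:=\log n$ and $\Delta:=\Delta(H)$. We let $C_0$ be a large absolute constant and assume that $n$ is large and
$$\Delta\le\delta^{100}n,\qquad\text{where }\delta:=\ell^{-C_0D}.$$
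Thus $\delta^{-1}\le n^{1/100}$ and $D=o(\ell)$.

Implicit constants are absolute and independent of $C_0$. We write $\delta^+$ for any quantity of absolute value at most $\delta^c$, where $c>0$ is such a constant. Only finitely many values of $c$ occur and $C_0$ is chosen last, so $\ell^{O(D)}\delta^+=\delta^+$. We write *whp* for probability $1-e^{-\Omega(\ell^2)}$, which permits union bounds over $N^{O(D)}$ events. We omit floors where they do not matter.

A *colour* is a pair $\{g,-g\}$ with $0\neq g\in\mathbb Z_N$, and we identify it with its member in $[n]$. The *resources* are the elements of two disjoint copies of $\mathbb Z_N$, called *labels* and *differences*. The group $\mathbb Z_N$ acts on resources by translation. A partial labelling $f$ *uses* the labels $f(v)$ and the differences $\pm(f(u)-f(v))$ on its edges.

If the labelled neighbours of $x$ have label set $S$, the *tile* $\tau_x$ consists of the label $0$ and the differences $-s$ for $s\in S$. Giving $x$ the label $z$ thus requires the resources $\tau_x+z$.

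A *pool* is a set of resources containing neither the difference $0$ nor two opposite differences. It comes with two *densities*, one for labels and one for differences. We write $q(r)$ for the density that applies to the resource $r$, and put $\pi(\tau):=\prod_{r\in\tau}q(r)$.

### 4.2. Probabilistic tools

Besides Chernoff's bound, we use the following special cases of standard inequalities.

**Theorem 4.1** (Freedman [8]). *Let $(\xi_t)$ be an adapted sequence with $|\xi_t|\le b$ and $\sum_t\mathbb E[|\xi_t|\mid\text{past}]\le\mu$. Then whp all partial sums of $\xi_t-\mathbb E[\xi_t\mid\text{past}]$ have absolute value at most $\ell\sqrt{b\mu}+\ell^2b$. In particular, whp $\sum_t\xi_t\le2\mu+2\ell^2b$.*

**Theorem 4.2** (McDiarmid [14]). *Suppose a function of independent variables changes by at most $b_i$ when the $i$th variable is changed. Then whp it is within $\ell(\sum_i b_i^2)^{1/2}$ of its mean.*

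**Theorem 4.3** (Matrix Azuma inequality [19]). *Let $(X_t)$ be a martingale difference sequence of real matrices with $O(n)$ rows and columns and operator norms $\|X_t\|\le b_t$. Then whp $\|\sum_t X_t\|\le\ell(\sum_t b_t^2)^{1/2}$.*

If one of our processes aborts, all martingales are stopped at that time.

**Lemma 4.4.** *Suppose an injective partial labelling is extended injectively, one vertex at a time, and each label has conditional probability at most $p$. Let $\mathcal Q$ be a multiset of ordered pairs $(u,v)$ of distinct vertices, with $u$ initially unlabelled. Suppose every vertex is the first entry of at most $b$ pairs. Then whp, for every $g$, at most $2p|\mathcal Q|+4\ell^2b$ pairs get $f(u)-f(v)=g$.*

*Proof.* Count each pair when its second label is chosen. It has conditional probability at most $p$ of being counted. A pair counted when $y$ is labelled has as its first entry either $y$ or the vertex with label $f(y)+g$. So each step counts at most $2b$ pairs, and Theorem 4.1 applies. $\square$

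### 4.3. Closed sets and templates

A vertex set $W$ is *closed* in a graph if every vertex outside $W$ has fewer than $2D$ neighbours in $W$.

**Fact 4.5.** *In a $D$-degenerate graph, every vertex set $S$ lies in a closed set of size at most $2|S|$.*

Indeed, repeatedly add a vertex with at least $2D$ neighbours in the current set. After $k$ additions, counting edges gives $2Dk\le D(|S|+k)$.

Montgomery [15] proved that for large $h$ there is a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y\cup Z$, where $|X|=3h$ and $|Y|=|Z|=2h$, in which $X$ can be matched onto $Y\cup Z'$ for every $h$-subset $Z'\subseteq Z$. Moving $h-s$ vertices of $Z$ to $Y$ and deleting $s$ others gives the following.

**Lemma 4.6.** *For large $h$ and $0\le s\le h$, there is a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y\cup F$, where $|X|=3h$, $|Y|=3h-s$ and $|F|=h$, in which $X$ can be matched onto $Y\cup J$ for every $s$-subset $J\subseteq F$.*

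### 4.4. Hypergraph matchings

For a weight function $\omega$ on the edges of a hypergraph, let $\omega(v)$ and $\omega(u,v)$ be the total weights of the edges containing $v$ and $\{u,v\}$, respectively. The next lemma is in the spirit of results of Kahn [12] and of Delcourt and Postle [5]. We need growing edge sizes and a bound on the probabilities, so we include a proof. It uses martingale reweighting, as in the work of Blikstad, Svensson, Vintan and Wajc [4].

**Lemma 4.7.** *Let $\eta\ge\ell^{-70}$. Consider a hypergraph on $O(n)$ vertices $X\cup Y$ in which each edge consists of one vertex of $X$ and at most $6D$ vertices of $Y$. Let $\omega\ge0$ satisfy*

- *$\omega(x)=1$ for all $x\in X$, and $\omega(y)\le1-\eta$ for all $y\in Y$;*
- *$\omega(u,v)\le\delta^+$ for all distinct $u,v$.*

*Then there is a random process which treats the vertices of $X$ in turn and whp selects disjoint edges covering $X$. At each step, an edge $e$ is selected with conditional probability at most $\ell^{O(D)}\omega(e)$.*

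*Proof.* Write $X=\{x_1,x_2,\dots\}$ and $K:=(2/\eta)^{6D}=\ell^{O(D)}$. For an edge $e$, let $e^\circ:=e\cap Y$ and let $x_{t(e)}$ be its vertex in $X$.

We maintain numbers $r_t(y)$ for $y\in Y$, with $r_0(y)=1$. Let $M_t(y):=1/r_t(y)$ if $y$ is uncovered after step $t$, and $M_t(y):=0$ otherwise. Put $M_t(S):=\prod_{y\in S}M_t(y)$. At step $t$, let $\Sigma_t:=\sum_{e\ni x_t}\omega(e)M_{t-1}(e^\circ)$. Select $e\ni x_t$ with probability $\omega(e)M_{t-1}(e^\circ)/\Sigma_t$, call it $e_t$, and set
$$r_t(y):=r_{t-1}(y)-\frac1{\Sigma_t}\sum_{e\ni x_t,y}\omega(e)M_{t-1}(e^\circ\setminus\{y\}).$$
For every vertex $v$ define
$$\Phi_t(v):=\sum_{e\ni v}\omega(e)\,M_{\min\{t,\,t(e)-1\}}(e^\circ\setminus\{v\}),$$
so that $\Phi_0(v)=\omega(v)$. We abort as soon as $|\Phi_t(v)-\omega(v)|>\eta/8$ for some $v$.

Suppose we have not aborted before step $t$. Then $\Sigma_s=\Phi_{s-1}(x_s)\ge1-\eta/8$ for all $s\le t$. Hence
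$$1-r_t(y)\le\frac{\Phi_{t-1}(y)}{1-\eta/8}\le1-\frac\eta2 .$$
So $M_t(S)\le K$ whenever $|S|\le6D$, and $e$ is selected with probability at most $2K\omega(e)$.

Let $h_t(y)$ and $h_t(y,y')$ be the conditional probabilities that $e_t$ contains $y$, or both $y$ and $y'$. Then
$$h_t(y)\le\delta^+,\qquad\sum_th_t(y)\le2K,\qquad\sum_th_t(y,y')\le\delta^+.$$
For uncovered $y$ we have $r_t(y)=r_{t-1}(y)(1-h_t(y))$. Therefore
$$M_t(S)=M_{t-1}(S)\,\frac{\mathbf 1[S\cap e_t=\emptyset]}{\prod_{y\in S}(1-h_t(y))}.$$
Put $h_t^S:=\sum_{y\in S}h_t(y)$. By inclusion–exclusion, the conditional mean of $M_t(S)-M_{t-1}(S)$ is
$$O(K)\Big((h_t^S)^2+\sum_{y\ne y'\in S}h_t(y,y')\Big),$$
and the conditional mean of its absolute value is $O(Kh_t^S)$. Summed over $t$, these are $\delta^+$ and $\ell^{O(D)}$, respectively. As $\omega(v)\le1$, the same two bounds hold for the increments of $\Phi_t(v)$.

Finally, each increment of $\Phi_t(v)$ has absolute value at most $K\sum_{y\in e_t^\circ\setminus\{v\}}\omega(v,y)+\delta^+=\delta^+$. By Theorem 4.1, whp $\Phi_t(v)=\omega(v)+\delta^+$ for all $t$ and $v$, so the process does not abort. $\square$

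## 5. Absorbing colours

In this section we build the absorber that deals with the last few colours.

**Lemma 5.1.** *Let $I$ be an independent set of at least $n/\ell^3$ vertices of $H$, all of the same degree $d\le4D$. Let $\delta^{-10}/2\le h\le\delta^{-10}$ and $0\le s\le h$. Then there are a set $I^*\subseteq I$, a set $W_0\supseteq N_H(I^*)$ that is closed in $H-I^*$, a rainbow labelling $f$ of $H[W_0]$, and sets $U^*$ of labels and $C^*$ of colours not used by $f$, with the following properties.*

*(i) For every $s$-subset $J\subseteq[h]$, we can extend $f$ to a rainbow labelling of $W_0\cup I^*$, using labels in $U^*$ and exactly the new colours $C^*\cup J$.*

*(ii) Let $\mathcal B_0$ consist of the resources used by $f$, the labels in $U^*$ and both differences of each colour in $C^*$. Then $|I^*|,|W_0|,|\mathcal B_0|\le\delta^{-11}$, and every interval of length at most $\sqrt n$ contains $\ell^{O(1)}$ elements of $\mathcal B_0$.*

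*Proof.* Take the graph from Lemma 4.6. Identify $F$ with the colours $[h]$, and $Y$ with the first $3h-s$ positive multiples of $\lceil2\sqrt n\rceil$. We will use at most $h\ell^3$ vertices of $I$, which form $I^*$. Since $h\ell^3d\Delta<|I|$, we can choose them with pairwise disjoint neighbourhoods. All labels will be affine forms in variables whose values are fixed at the end. Division by $2$ is possible because $N$ is odd.

*Step 1. Choosers.* Each $x\in X$ is represented by a vertex of $I^*$. Let $O_x$ be the set of at most $100$ colours adjacent to $x$ in the template. Take new variables $\zeta,b_2,\dots,b_d,b_2',\dots,b_d'$, and give the $H$-neighbours of $x$ the labels $\zeta,\zeta-b_2,\dots,\zeta-b_d$. For $c\in O_x$, giving $x$ the label $\zeta+c$ produces the differences $c,c+b_2,\dots,c+b_d$.

*Step 2. Switches.* For each chooser $x$, each $c\in O_x$ and each $2\le i\le d$, we build a switch between $g:=c+b_i$ and $b_i'$. Put $t:=b_i'-g$ and take $2d$ new vertices $v_1,\dots,v_d,v_1',\dots,v_d'$ of $I^*$. Take new variables $\zeta_j,\zeta_k'$ for $j,k\in[d]$, and $a_{jk}$ for $(j,k)\in[d]^2\setminus\{(1,1)\}$. Set
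$$a_{11}:=g,\qquad a_{11}':=t/2,\qquad a'_{jk}:=a_{jk}+t\quad\text{for }(j,k)\ne(1,1).$$
The $k$th neighbour of $v_j$ gets the label $\zeta_j-a_{jk}$. The $j$th neighbour of $v_k'$ gets the label $\zeta_k'-a_{jk}'$.

In the *off* state, $v_j$ and $v_k'$ get the labels $\zeta_j$ and $\zeta_k'$. In the *on* state they get $\zeta_j+t$ and $\zeta_k'-t$. Both states use the colours of $t/2$ and of $a_{jk}$ and $a_{jk}+t$ for $(j,k)\ne(1,1)$. In addition, the off state uses $g$ and the on state uses $b_i'$.

Let $C^*$ consist of $Y$ and all colours used by the switches in either state. Let $U^*$ consist of all possible labels of vertices in $I^*$. Given $J$, match $X$ onto $Y\cup J$. If $x$ is matched to $c$, give it the label $\zeta+c$, turn on its switches for $c$, and turn off its other switches. This uses each colour of $C^*\cup J$ once.

*Step 3. Choosing the variables.* Obtain $W_0$ from $N_H(I^*)$ by Fact 4.5, and label each additional vertex with a new variable. We check that all relevant forms are distinct. For labels this is clear from the construction. For colours we compare forms up to sign.

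For a chooser, the differences within its neighbourhood are $b_i$ and $b_i-b_{i'}$. For a switch, the differences within its neighbourhoods are
$$a_{1k}-g,\qquad a_{j1}+t/2\qquad(j,k\ge2),$$
and the differences of two variables $a_{jk}$ in a common row or column. Each of these arises from only one pair of vertices, and none occurs in $C^*$. The forms in $C^*$ are also distinct.

Every other edge of $H[W_0]$ joins two different neighbourhoods, where we regard each additional vertex as its own neighbourhood. Its form involves the translation variables of both. If two such edges had the same form, then two differences within distinct neighbourhoods would coincide, which we have excluded.

Now choose all variables independently and uniformly in $\mathbb Z_N$. There are at most $\delta^{-11}\le n^{0.11}$ forms, including negatives and the constants in $[h]$. Their coefficients are bounded multiples of $1/2$. Two forms with different linear parts are therefore within distance $\sqrt n$ with probability $O(n^{-1/2})$. Fix an outcome in which this never happens.

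Distinct forms with the same linear part take distinct values, so (i) holds. A nonzero linear part involves at most two of the choosers (with their switches) and additional vertices, so it is shared by $\ell^{O(1)}$ forms. The constants in $\pm Y$ are more than $\sqrt n$ apart. This gives (ii). $\square$

## 6. Approximate Embedding Lemma

The following lemma labels a whole independent set, using almost all of a given pool. A *placement* of $x$ is an element $z\in Z_x$ with $\tau_x+z\subseteq\mathcal P$.

**Lemma 6.1** (Approximate Embedding Lemma). *Let $\eta\ge\ell^{-65}$ and $\delta^{-10}\le R\le N$. Let $X$ be an independent set of at most $R$ unlabelled vertices, with tiles $\tau_x$ of size at most $6D$ and sets $Z_x\subseteq\mathbb Z_N$ with $\ell^{-80}R\le|Z_x|\le R$. Let $\mathcal P$ be a pool with densities at least $\ell^{-80}$, and let $\mathcal B$ be a set of resources. Assume the following.*

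*(E1) If $|\tau|\le18D$ and $Z$ is an intersection of at most three translates of sets $Z_x$, then $|\{z\in Z:\tau+z\subseteq\mathcal P\}|=\pi(\tau)|Z|+\delta^+R$.*

*(E2) Any two distinct resources both lie in $\tau_x+z$ for at most $\delta^+R$ pairs $(x,z)\in X\times\mathbb Z_N$.*

*(E3) Every resource $r$ satisfies*
$$\lambda(r):=\sum_{x\in X}\frac{|\{z\in Z_x:r\in\tau_x+z\}|}{q(r)|Z_x|}\le1-\eta.$$

*(E4) For each $x$, at most $\eta\,\pi(\tau_x)|Z_x|/10$ placements $z$ have $(\tau_x+z)\cap\mathcal B\neq\emptyset$.*

*Then there is a random process which whp chooses placements $z_x$ for all $x\in X$ such that the sets $\tau_x+z_x$ are disjoint and avoid $\mathcal B$. It treats the vertices in turn, and each label has conditional probability at most $\ell^{O(D)}/R$.*

*Proof.* Give each placement of $x$ the weight $1/(\pi(\tau_x)|Z_x|)$. By (E1), the total weight at $x$ is $1+\delta^+$. Let $\Lambda(r)$ be the total weight of the placements using $r$. We claim that for all $x\in X$ and $u\in\tau_x$,
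$$\sum_{z\text{ a placement of }x}\big(\Lambda(u+z)-\lambda(u+z)\big)^2\le\delta^+R.\tag{6.1}$$

Consider the pairs $(x',u')$ with $x'\in X$ and $u'\in\tau_{x'}$ of the same kind as $u$. For each, let $\sigma':=(\tau_{x'}\setminus\{u'\})+(u-u')$. If $u+z\in\mathcal P$, then
$$\Lambda(u+z)-\lambda(u+z)=\sum_{(x',u')}\frac{\mathbf 1[z+u-u'\in Z_{x'}]}{q(u)|Z_{x'}|}\left(\frac{\mathbf 1[\sigma'+z\subseteq\mathcal P]}{\pi(\sigma')}-1\right).$$
Square this and sum over the placements $z$ of $x$. We obtain one term for each choice of $(x',u')$ and $(x'',u'')$, so at most $(6DR)^2$ terms.

If $\tau_x,\sigma',\sigma''$ are pairwise disjoint, expand the product and apply (E1) four times. The main terms cancel, leaving $\delta^+/R$. By (E2), each resource lies in $\sigma'$ for at most $\delta^+R$ pairs $(x',u')$. So there are only $\delta^+R^2$ other terms, and each is at most $\ell^{O(D)}/R$. This proves (6.1).

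Delete all placements that meet $\mathcal B$ or use a resource $r$ with $\Lambda(r)>1-3\eta/4$. By (6.1), (E3) and (E4), each $x$ keeps weight at least $1-\eta/4$. Rescale so that each $x$ has weight $1$. Every resource now has weight at most $1-\eta/2$.

Each placement has weight at most $\ell^{O(D)}/R$. By (E2), all pair weights in the hypergraph with edges $\{x\}\cup(\tau_x+z)$ are therefore $\delta^+$. Lemma 4.7 completes the proof. $\square$

## 7. Proof of Theorem 1.4

Theorem 1.4 follows from the next two lemmas. In both, $H$ satisfies the assumptions of Section 4.1. An edge is *isolated* if it forms a component.

**Lemma 7.1.** *If at least $n/\ell^2$ edges of $H$ are not isolated, then $H$ has a $\rho$-labelling.*

**Lemma 7.2.** *If fewer than $n/\ell^2$ edges of $H$ are not isolated, then $H$ has a $\rho$-labelling.*

**Proof of Lemma 7.1.** The assumption gives $|V(H)|\le N-n/(2\ell^2)$. Put $\eta:=\ell^{-15}$ and $\varepsilon:=\ell^{-30}$, and define
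$$R_0:=N,\quad m_0:=\ell^{-60}n,\qquad R_j:=0.9^{j-1}n,\quad m_j:=\ell^{-70}R_j\quad(j\ge1).$$
Let $u_j:=m_j/1000$, which will be roughly the number of leftover colours entering level $j$. Let $L\le10\ell$ be maximal with $R_L\ge\delta^{-10}$. Set $T_0=F_0=\Omega_0:=\mathbb Z_N$, and for $j\ge1$ define the integer intervals
$$T_j:=[0.4R_j,\,0.6R_j],\qquad F_j:=[-0.6R_j,\,0.6R_j],\qquad\Omega_j:=[1,R_{j+1}].$$

*Step 1. Partitioning $H$.*

The graph $H$ has at least $n/D$ vertices, at least half of them have degree at most $4D$, and $H$ is $(D+1)$-colourable. So it has an independent set $I$ of at least $n/\ell^3$ vertices of the same degree $d\le4D$. Apply Lemma 5.1 with $h:=\lfloor R_{L+1}\rfloor$ and $s:=\lfloor u_{L+1}\rfloor$. Let $I':=I\setminus(I^*\cup W_0\cup N_H(W_0))$, so that $|I'|\ge n/(2\ell^3)$.

Fix a degeneracy order of $H$. Give the vertices outside $I$ independent random roles: *$j$-far* with probability $1/(2d(L+1))$ for each $0\le j\le L$, and *near* otherwise. Call $x\in I'$ *short* if all its neighbours are near. Call it *$j$-long* if its last neighbour is $j$-far and its other neighbours are near.

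Each of these events has probability at least $\ell^{-2}$. Since $\sum_v\deg(v)^2\le2n\Delta$, Theorem 4.2 gives an outcome with at least $n/\ell^6$ vertices of each kind. Choose disjoint random sets $I_0,\dots,I_L$, where $I_j$ consists of $m_j':=m_j/20$ vertices that are $j$-long and $m_j-m_j'$ short vertices. By Chernoff's bound we may assume that
$$\text{every vertex has at most }\delta R_j\text{ neighbours in }I_j.\tag{7.1}$$

By Fact 4.5, extend $W_0\cup\bigcup_jN_H(I_j)$ to a set $W$ that is closed in $H-I^*-\bigcup_jI_j$. Then $|W|\le\ell^{-59}n$. We will label $W\setminus W_0$ after $W_0$, in the degeneracy order. Each of its vertices then has at most $3D$ earlier neighbours.

Next consider the vertices outside $W\cup I^*\cup\bigcup_jI_j$. In the graph they induce, repeatedly remove all vertices of degree at most $4D$. This gives at most $2\ell$ layers. Take the layers in reverse order and split each into $D+1$ independent sets. We obtain at most $\ell^2$ *batches*, to be labelled after $W$. Each vertex in a batch has fewer than $6D$ earlier neighbours.

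We record the pairs whose differences have to be controlled.

- The multiset $\mathcal Q$ contains, for each vertex in $W\setminus W_0$ or in a batch, all ordered pairs of distinct earlier neighbours.
- The multiset $\mathcal Q_j$ contains, for each $x\in I_j$, all pairs $(u,v)$ of distinct vertices such that $u\in N_H(x)$, and $v$ lies in $N_H(x)$ or is an earlier neighbour of a vertex in $N_H(x)$.

*Step 2. Labelling $W$.*

Each $v\in W\setminus W_0$ gets a *window* $Z_v$, as follows.

- If $v$ is $j$-far and has a neighbour in $I_j$, let $Z_v:=F_j$.
- If $v$ is near and has a neighbour in some $I_j$ with $j\ge1$, let $Z_v:=[1,\eta^2R_j]$ for the largest such $j$.
- Otherwise let $Z_v:=\mathbb Z_N$.

Call $v$ *global* if $Z_v=\mathbb Z_N$. At most $\ell^{-69}n$ vertices of $W\setminus W_0$ are not global. All windows have size at least $\delta^{-9}$, and
$$\sum_v\frac1{|Z_v|}\le\frac{|W|}N+\sum_{j=1}^L\frac{2dm_j}{\eta^2R_j}\le\ell^{-37}.\tag{7.2}$$

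A resource is *blocked* if it lies in $\mathcal B_0$ or is used by the labelling of $W$ so far. A label $z\in Z_v$ is *valid* for $v$ if $\tau_v+z$ contains no blocked resource and no two opposite differences.

To label $v$, choose a uniformly random *proposal* in $Z_v$. If it is invalid, replace it by a uniformly random valid label. If $v$ is global, we *mark* all resources that its proposal would use, whether or not it is valid. We abort if either of the following fails.

(P1) In every interval of at least $\delta^{-9}$ resources, at most an $\varepsilon$-fraction is blocked.

(P2) For every $g$, at most $\delta^{1/2}n$ labelled pairs in $\mathcal Q$, and at most $\delta^{1/2}R_j$ labelled pairs in $\mathcal Q_j$, have difference $g$.

While (P1) holds, $f(v)$ is uniform on a set of at least $(1-\ell\varepsilon)|Z_v|$ labels. The vertex $v$ blocks at most $\ell$ resources, and it blocks any given one with conditional probability at most $\ell/|Z_v|$. Moreover, (P2) and (7.1) imply the following, for those $x\in I_j$ whose neighbours have all been labelled:
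$$\text{any two distinct resources both lie in }\tau_x+z\text{ for at most }\delta^+R_j\text{ pairs }(x,z).\tag{7.3}$$

Let $d_v$ be the number of earlier neighbours of $v$, and put
$$\alpha_1:=\prod_{v\text{ global}}(1-1/N),\qquad\alpha_2:=\prod_{v\text{ global}}(1-2d_v/N).$$
Both numbers are at least $1-\ell^{-58}$.

**Claim 1.** *Whp the process does not abort, and at its end the following hold.*

*(P3) If $\tau$ consists of $i$ labels and $k$ differences, with $i+k\le18D$, then $\tau+z$ contains no marked resource for $(\alpha_1^i\alpha_2^k+\delta^+)N$ values of $z$.*

*(P4) At most $\ell^{-67}n$ resources are blocked but not marked.*

*Proof of claim.* Property (P1) follows from (7.2), Theorem 4.1 and Lemma 5.1(ii).

For (P2), apply Lemma 4.4 with $p=\delta^8$. We have $|\mathcal Q_j|\le\ell^3m_j$, and can take $b=\ell^2\delta R_j$. We also have $|\mathcal Q|\le\ell^2n$, and can take $b=\ell\Delta$ after setting aside the at most $\ell\Delta|W_0|\le\delta n$ pairs whose first entry is in $W_0$.

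Whp at most $3\ell\varepsilon\cdot\ell^{-59}n$ proposals are replaced. A blocked, unmarked resource comes from such a vertex, from a vertex that is not global, or from $\mathcal B_0$. This gives (P4).

For (P3), let $Y$ be the current number of $z$ for which $\tau+z$ is unmarked. Consider a global vertex $v$ whose earlier neighbours have label set $S$. Its proposal marks a label $r$ if it equals $r$. It marks a difference $r$ if it equals $s\pm r$ for some $s\in S$. For each $z$, this gives a list of $i+2kd_v\le\ell^2$ proposals that mark an element of $\tau+z$.

Two entries of this list in which $z$ has opposite signs agree for only one value of $z$. Two entries in which $z$ has the same sign can agree only if $S$ contains one of $\ell^2$ given labels, or has two elements with one of $\ell^2$ given differences. By (P2) and the bound on $\Delta$, this happens for only $\delta^+n$ vertices $v$.

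For every other global $v$, the conditional mean of the new value of $Y$ is
$$Y\,(1-1/N)^i(1-2d_v/N)^k+O(\ell^6/N).$$
Every step changes $Y$ by at most $\ell^2$. Divide $Y$ by the product so far of the factors $(1-1/N)^i(1-2d_v/N)^k$, which is at least $1/2$. The resulting process has increments $O(\ell^2)$ and total drift $\delta^+N$. Theorem 4.1 gives (P3). $\blacksquare$

From now on $\mathcal B$ denotes the set of resources that are blocked at the end of Step 2.

*Step 3. Colour splitting.*

We choose disjoint random pools, independently of Step 2. There are two pools $\mathcal P_j,\mathcal P_j'$ for each level $0\le j\le L$, and one pool $\mathcal P_B$ for each batch $B$. Let $e_B$ be the number of edges from $B$ to earlier vertices, and let $\gamma:=\ell^{-63}$. The densities are as follows.

| Pool | Labels | Differences |
|---|---|---|
| $\mathcal P_j$ | $20m_j/R_j$ | $\big((d-1)u_j+u_{j+1}/2\big)/\lvert T_j\rvert$ |
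| $\mathcal P_j'$ | $20m_j/R_j$ | $\big(d(m_j-u_j)+u_{j+1}/2\big)/\lvert\Omega_j\rvert$ |
| $\mathcal P_B$ | $(1+2\gamma)\lvert B\rvert/(\alpha_1N)+\ell^{-70}$ | $(1+2\gamma)e_B/(\alpha_2N)+\ell^{-70}$ |

Independently, each label joins at most one pool, and each colour puts at most one of its two differences into at most one pool. Each label and each nonzero difference lies in a given pool with probability equal to the stated density.

For this to be possible, the label densities must sum to at most $1$, and the difference densities to at most $1/2$. The first condition holds since $|V(H)|\le N-n/(2\ell^2)$. For the second, let $e_{\rm g}:=\sum_{v\text{ global}}d_v$. Then $\sum_Be_B\le n-e_{\rm g}-dm_0$ and $\alpha_2N\ge N-2e_{\rm g}$. So the sum is at most
$$\Big(\frac12-\frac{dm_0}N\Big)+\frac{dm_0-u_0}N+O(\gamma)<\frac12 .$$

Let $\mathcal P$ be one of these pools, let $|\tau|\le18D$, and let $Z\subseteq\mathbb Z_N$ be determined by Step 2. For all but $\ell^2$ values of $z$ we have $\mathbb P[\tau+z\subseteq\mathcal P]=\pi(\tau)$. Each label or colour affects at most $\ell$ values of $z$. By Theorem 4.2, whp
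$$|\{z\in Z:\tau+z\subseteq\mathcal P\}|=\pi(\tau)|Z|\pm\ell^3\sqrt{|Z|}.\tag{7.4}$$
We use (7.4) for only $N^{O(D)}$ choices of $\tau$ and $Z$, so whp it holds for all of them.

*Step 4. Options for covering a colour.*

Fix $j$, and write $R:=R_j$ and $\varphi:=|T_j|/|F_j|\ge1/7$. For a long vertex $x\in I_j$, let $a_x$ be the label of its far neighbour. Let $\tau_x^\circ$ be the tile formed from its near neighbours only, and put $\sigma_x:=\tau_x^\circ+a_x$.

If $x$ gets the label $a_x+c$, it uses the colour $c$ and the resources $\sigma_x+c$. We call $\{c,x\}\cup(\sigma_x+c)$ an *option* of $c$ if
$$a_x+c\in T_j\qquad\text{and}\qquad\sigma_x+c\subseteq\mathcal P_j\setminus\mathcal B.$$
By (7.3), any given resource lies in $\sigma_x+c$ for at most $\delta^+R$ vertices $x$. Let $\pi:=\pi(\tau_x^\circ)$, computed for $\mathcal P_j$; this does not depend on $x$. Put
$$g_j:=(1-\ell^{-24})\pi\varphi m_j',$$
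and note that $g_j\ge\ell^{-O(D)}R$.

**Claim 2.** *Whp every colour $c\le R$ has at least $g_j$ options.*

*Proof of claim.* Call a long vertex $x\in I_j$ *free* if $a_x+c\in T_j$ and $\sigma_x+c$ contains no element of $\mathcal B$ and no two opposite differences. This depends only on Step 2. Let $y$ be the far neighbour of $x$, and recall that $y$ is labelled after the other neighbours of $x$. We bound the number of $x$ that are not free.

First, $T_j-c\subseteq F_j$. So when $y$ is labelled, $a_x+c\in T_j$ has conditional probability at least $\varphi-\ell\varepsilon$. By (P1), the conditional probability that $\sigma_x+c$ contains a resource blocked before this step, or two opposite differences, is $O(\ell\varepsilon)$.

Second, $y$ itself may block an element of $\sigma_x+c$. As $c\neq0$, this requires
$$a_x+c-f(u)=\pm(a_x-f(v))$$
for a near neighbour $u$ of $x$ and an earlier neighbour $v$ of $y$. With the minus sign, this determines $a_x$ from $u$ and $v$, so it has conditional probability $\delta^+$. With the plus sign it says $f(u)-f(v)=c$, which by (P2) concerns only $\delta^+R$ vertices $x$.

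By (7.1), each $y$ serves at most $\delta R$ vertices $x$. Theorem 4.1 therefore shows that whp at least $(\varphi-O(\ell\varepsilon))m_j'$ vertices $x$ pass these tests.

Third, an element of $\sigma_x+c$ may be blocked by a vertex $v$ later than $y$. Each $v$ does this for at most $\delta^+R$ vertices $x$, and for at most $dm_j'\ell/|Z_v|$ in conditional expectation. By (7.2) and Theorem 4.1, whp we lose at most $\varepsilon m_j'$ vertices in this way.

Thus at least $(1-\ell^{-25})\varphi m_j'$ vertices are free. Now expose the pools. Each free vertex gives an option with probability $\pi$, and each label or colour affects $\delta^+R$ of them. By Theorem 4.2, whp the number of options is within $\delta^+R$ of its mean. $\blacksquare$

The next claim will allow us to cover an arbitrary leftover evenly. A *row* is a resource in $\mathcal P_j$ or a long vertex of $I_j$.

**Claim 3.** *Whp there is a matrix $E$ with $\|E\|\le\delta^+R$ such that, for every row $r$ and colour $c$, the number of options of $c$ containing $r$ is at most*
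$$(1-\ell^{-12})\frac{g_j}{u_j}+E(r,c).$$

*Proof of claim.* We treat the two kinds of rows separately. Columns are indexed by $\mathbb Z_N$.

For resources, condition on the pools and expose Step 2. Define matrices
$$G_x(r,z):=\mathbf 1[z\in T_j,\ r\in\tau_x^\circ+z\subseteq\mathcal P_j],\qquad\Pi_a(z,c):=\mathbf 1[z=a+c].$$
The number to be bounded is at most the $(r,c)$ entry of $\sum_xG_x\Pi_{a_x}$.

For a far vertex $y$, let $G_y$ be the sum of $G_x$ over the long neighbours $x\in I_j$ of $y$. This matrix is determined before $y$ is labelled, and $\|G_x\|\le d$ for each $x$. By (7.1) and Theorem 4.3, whp
$$E:=\sum_yG_y\big(\Pi_{f(y)}-\mathbb E[\Pi_{f(y)}\mid\text{past}]\big)$$
has norm at most $\ell(4d^2\delta Rm_j)^{1/2}=\delta^+R$.

Each entry of the conditional expectation is at most $1/((1-\ell\varepsilon)|F_j|)$. So the number to be bounded is at most
$$\frac{\Gamma(r)}{(1-\ell\varepsilon)|F_j|}+E(r,c),\qquad\text{where }\Gamma(r):=\sum_{x,z}G_x(r,z).$$

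Let $d_r:=1$ if $r$ is a label, and $d_r:=d-1$ if it is a difference. Now condition instead on Step 2 and on $r\in\mathcal P_j$. At most $d_rm_j'$ pairs $(x,z)$ can contribute to $\Gamma(r)$, each with probability at most $\pi/q(r)$. By (7.3) and Theorem 4.2, whp $\Gamma(r)\le d_rm_j'\pi/q(r)+\delta^+R$. The first term in the last display is therefore at most
$$\left((1+O(\ell^{-24}))\frac{d_ru_j}{q(r)|T_j|}+\delta^+\right)\frac{g_j}{u_j}.$$
For labels, $d_ru_j/(q(r)|T_j|)\le1/2$. For differences, this fraction is at most $1-u_{j+1}/(2du_j)\le1-\ell^{-11}$. This gives the required bound.

For long vertices $x$, set
$$E(x,c):=\mathbf 1[a_x+c\in T_j]\,\big(\mathbf 1[\sigma_x+c\subseteq\mathcal P_j]-\pi\big).$$
The number to be bounded is at most $\pi+E(x,c)$, and $\pi\le g_j/(2u_j)$.

If $\sigma_x\cap\sigma_{x'}=\emptyset$, then by (7.4) the rows $x$ and $x'$ of $E$ have inner product $\delta^+R$. For each $x$ there are only $\delta^+R$ other choices of $x'$, and each gives an inner product of absolute value at most $R$. So the Gram matrix of these rows has absolute row sums at most $\delta^+R^2$. Hence this part of $E$ also has norm $\delta^+R$. $\blacksquare$

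*Step 5. Labelling the batches.*

We label the batches in order, and abort if the bound on $\mathcal Q$ in (P2) fails. For a batch $B$, apply Lemma 6.1 with $R=N$, all $Z_x=\mathbb Z_N$, and $\gamma$ in place of $\eta$. As the pool we take the unmarked part of $\mathcal P_B$, with the two densities multiplied by $\alpha_1$ and $\alpha_2$.

Condition (E1) follows from (P3) and (7.4). Condition (E2) follows from (P2) and the bound on $\Delta$. Condition (E3) holds by the choice of densities. By (P4), at most $\ell^{-66}n$ translates of a tile meet an unmarked element of $\mathcal B$, so (7.4) gives (E4).

Each label is chosen with conditional probability at most $\ell^{O(D)}/N\le\delta^8$. Applying Lemma 4.4 to Steps 2 and 5 together shows, as in Claim 1, that whp the bound on $\mathcal Q$ never fails.

Fix an outcome in which all the events above hold. Every vertex outside $I^*\cup\bigcup_jI_j$ is now labelled, and the labelling is rainbow.

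*Step 6. Induction over the levels.*

Let $C_j$ be the set of colours of the unblocked differences in
$$\big(\mathcal P_j\cap(T_j-[0,\eta^2R_j])\big)\cup(\mathcal P_j'\cap\Omega_j).$$
These sets are pairwise disjoint, disjoint from $C^*$, and so far unused. For $j\ge1$ we have $C_j\subseteq[1,R_{j+1}]$. By (P1) and (7.4),
$$|C_j|=dm_j-u_j+u_{j+1}\pm\eta m_j.$$

Suppose that $I_0,\dots,I_{j-1}$ have been labelled, each from its own two pools and without using colours of $C_j\cup\dots\cup C_L\cup C^*$. Let $J_j$ be the set of unused colours outside this union, and suppose that $J_j\subseteq[1,R_j]$. This is trivial for $j=0$.

There are as many unused colours as edges still to be coloured. Since the $m_i$ decrease geometrically,
$$|J_j|=s+\sum_{i=j}^L(dm_i-|C_i|)=(1+O(\eta))u_j.\tag{7.5}$$
We will label $I_j$ using all colours of $J_j$, and otherwise only colours of $C_j$. Then $J_{j+1}\subseteq C_j$ and hence $J_{j+1}\subseteq[1,R_{j+1}]$, which continues the induction. Again write $R:=R_j$.

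*Step 6.1. Covering $J_j$.*

We assign weights to options in rounds. Let $J'$ be the set of colours not yet dealt with, initially $J_j$. Call a row $r$ *heavy* if $(E\mathbf 1_{J'})(r)>\ell^{-16}g_j$. By Claim 3, the number of heavy rows is at most
$$\frac{\|E\|^2|J'|}{(\ell^{-16}g_j)^2}=\delta^+|J'|.$$
Each row lies in at most $\ell R$ options in total. By Claim 2, all but $\delta^+|J'|$ colours of $J'$ therefore have at most an $\ell^{-16}$-fraction of their options meeting a heavy row. For each such colour, spread weight $1$ evenly over its options that avoid the heavy rows. Pass the other colours to the next round.

Every option gets weight at most $(1+2\ell^{-16})/g_j$. By Claim 3, in one round a row receives weight at most
$$(1+2\ell^{-16})\Big((1-\ell^{-12})\frac{|J'|}{u_j}+\ell^{-16}\Big).$$
There are at most $\ell$ rounds, and the sizes of the sets $J'$ sum to $(1+\delta^+)|J_j|$. By (7.5), each row has total weight at most $1-\eta$.

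By (7.3), any two vertices of the hypergraph of options lie in at most $\delta^+R$ common options. So all pair weights are $\delta^+$. Lemma 4.7, with $X=J_j$, gives disjoint options for all colours in $J_j$. We label the corresponding long vertices accordingly.

*Step 6.2. Labelling the rest of $I_j$.*

Let $X$ be the set of the remaining $m_j-|J_j|$ vertices of $I_j$. Let $q$ be the difference density of $\mathcal P_j'$. By (7.5),
$$d|X|\le(1-\ell^{-12})\,q|\Omega_j|.\tag{7.6}$$
We apply Lemma 6.1 with the pool $\mathcal P_j'$. Each $Z_x$ will be $\mathbb Z_N$ or an interval of length between $\eta R/2$ and $R/4$. Then (E1) follows from (7.4), (E2) is (7.3), and (E4) follows from (P1) and (7.4).

It remains to choose the sets $Z_x$ so that (E3) holds and all differences in $\tau_x+Z_x$ lie in $\Omega_j$. For $j=0$, we take $Z_x=\mathbb Z_N$ and use (7.6). Now let $j\ge1$, so that all near neighbours of $I_j$ have labels in $[1,\eta^2R]$.

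For long $x$, let $Z_x:=[0.1R,0.3R]$ if $a_x\le0$, and $Z_x:=[0.7R,0.9R]$ otherwise. All resulting differences lie in $\Omega_j$. Let $k\le m_j/20$ be the number of long vertices in $X$, and let $\mu(g)$ be their contribution to $q\lambda(g)$ for a difference $g$. The function $\mu$ is a sum of $dk$ uniform distributions on intervals of length about $R/5$. In particular, $\mu\le q/2$.

Split $\Omega_j$ into blocks $\beta$ of length $b:=\eta R$, discarding an incomplete last block. Let $\mu_\beta$ be the maximum of $\mu$ on $\beta$. Then
$$\sum_\beta b\mu_\beta\le(1+O(\eta))dk.$$
We assign each short vertex $x$ to a block, and let $Z_x$ be this block without its first $\eta^2R$ elements. All differences in $\tau_x+Z_x$ then lie in the block, and $x$ adds at most $d/((1-\eta)b)$ to $q\lambda$ there.

So $\beta$ can take $\lfloor((1-\eta)q-\mu_\beta)(1-\eta)b/d\rfloor$ short vertices without violating (E3) for differences. By (7.6), the total capacity is at least
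$$(1-O(\eta))\frac{q|\Omega_j|}d-(1+O(\eta))k-O(1/\eta)\ge|X|-k.$$
Hence all short vertices can be assigned. For a label $r$, long vertices contribute at most $m_j/R$ to $q(r)\lambda(r)$, and short vertices at most $q/d\le2m_j/R$. Since $q(r)=20m_j/R$, condition (E3) holds for labels too. Lemma 6.1 labels $X$ and completes the inductive step.

*Step 7. Completion.*

Only $I^*$ is unlabelled. The unused colours are $C^*\cup J_{L+1}$, where $J_{L+1}\subseteq[h]$. There are $|C^*|+s$ edges left, so $|J_{L+1}|=s$. The labels in $U^*$ are unused because they are blocked. Lemma 5.1(i) completes the labelling. $\square$

It remains to treat graphs that are almost matchings.

**Proof of Lemma 7.2.** Label the components with more than one edge greedily, in degeneracy order. At each step only $O(Dn/\ell^2+D^2)=o(n)$ labels are excluded.

Call a set of labels and colours *balanced* if it has twice as many labels as colours. After discarding surplus labels, the unused labels and colours form a balanced set that misses only $o(n)$ elements. We work inside this set. Call $\{u,w,c\}$ a *triple* if $u,w$ are labels, $c$ is a colour and $u-w=\pm c$. We need a partition into triples, which will label the isolated edges.

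*Step 1. An absorber.*

Let $p>0$ be a small absolute constant. Choose $p$-random sets $F_1$ of labels and $F_2$ of colours, and let $F:=F_1\cup F_2$. By Theorem 4.2 we may assume that $|F_1|,|F_2|=\Theta(pn)$, and that every element lies in at least $p^2n$ triples whose other two elements are in $F$. Put $k:=\lfloor p^2n/10\rfloor$.

Given distinct labels $u,w$ and a colour $c$, a *gadget* for them is a set that can be partitioned into triples both on its own and together with $u,w,c$. If $u-w=\pm c$, the empty set is a gadget. Otherwise, for $z\in\mathbb Z_N$, consider the labels
$$z,\quad z+c,\quad u':=\frac{u+z}2,\quad w':=\frac{w+z+c}2$$
and the colours of $z-u'$ and $z+c-w'$. The pairs $\{z,u'\}$ and $\{z+c,w'\}$ give the first partition. The pairs $\{u,u'\}$, $\{w,w'\}$ and $\{z,z+c\}$ give the second.

Since $u-w\ne\pm c$, these six elements are well defined and distinct for all but $O(1)$ values of $z$. Each takes any given value for at most two values of $z$. So we can find a gadget avoiding any given set of $O(pn)$ elements.

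Apply Lemma 4.6 twice.

- First let $F_1$ be the flexible set and $s=|F_1|-2k$. Let $Y$ consist of new labels, and represent each vertex of $X$ by a new label and a new colour.
- Then let $F_2$ be the flexible set and $s=|F_2|-k$. Let $Y$ consist of new colours, and represent each vertex of $X$ by two new labels.

Each template edge corresponds to two labels and a colour. Greedily choose disjoint gadgets for all these edges. The new elements and the gadgets form a set $A$ of size $O(pn)$, disjoint from $F$. It has the property that $A\cup(F\setminus F')$ can be partitioned into triples whenever $F'\subseteq F$ consists of $2k$ labels and $k$ colours. In particular, the set $S$ of elements outside $A\cup F$ is balanced.

*Step 2. Covering almost all of $S$.*

We find weights $O(1/N)$ on the triples in $S$ such that each element has weight exactly $1$. This is a simple form of regularity boosting (cf. [9]). Start with weight $1/N$ on each triple, and let $\theta(r)$ be $1$ minus the weight at $r$. Then $\|\theta\|_\infty=O(p)$.

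Since $S$ is balanced, $\theta$ has the same mean $\bar\theta$ on labels as on colours. Add
$$\big(\theta(u)+\theta(w)+\theta(c)-2\bar\theta\big)/N$$
to the weight of each triple $\{u,w,c\}$. Among all triples, those through a label contain every other label once and every colour twice. Those through a colour contain every label twice. As $S$ misses only $O(pN)$ elements, the weight at each $r$ increases by $\theta(r)+O(p\|\theta\|_\infty)$.

Thus the error shrinks by a factor $O(p)$. Iterating, we obtain in the limit the desired weights, all of size $(1+O(p))/N$.

Keep each colour of $S$ independently with probability $1-2/\ell$. Whp we discard $o(n)$ colours, and every label has weight at most $1-1/\ell$ in the remaining triples. Lemma 4.7, with the kept colours as $X$, gives disjoint triples covering all but $o(n)$ elements of $S$.

*Step 3. Completion.*

Greedily cover each remaining element of $S$ by a triple whose other two elements lie in $F$. Then add triples inside $F$, each through an unused colour of $F_2$, until exactly $k$ colours of $F_2$ are used. This is possible because at most $3k+o(n)$ elements of $F$ are ever used, and each lies in at most two triples through any given other element.

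Since $S$ is balanced, exactly $2k$ labels of $F_1$ have been used. The rest of $F$, together with $A$, can therefore be partitioned into triples. This proves Lemma 7.2, and with it Theorem 1.4. $\square$

## References

[1] P. Allen, J. Böttcher, D. Clemens, J. Hladký, D. Piguet and A. Taraz, *The tree packing conjecture for trees of almost linear maximum degree*, arXiv:2106.11720.

[2] P. Allen, J. Böttcher, D. Clemens and A. Taraz, *Perfectly packing graphs with bounded degeneracy and many leaves*, arXiv:1906.11558.

[3] P. Allen, J. Böttcher, J. Hladký and D. Piguet, *Packing degenerate graphs*, Adv. Math. 354 (2019).

[4] J. Blikstad, O. Svensson, R. Vintan and D. Wajc, *Online edge coloring is (nearly) as easy as offline*, arXiv:2402.18339.

[5] M. Delcourt and L. Postle, *Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings*, arXiv:2204.08981.

[6] S. Ehard, S. Glock and F. Joos, *A rainbow blow-up lemma for almost optimally bounded edge-colourings*, arXiv:1907.09950.

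[7] S. El-Zanati and C. Vanden Eynden, *On Rosa-type labelings and cyclic graph decompositions*, Math. Slovaca 59 (2009).

[8] D. Freedman, *On tail probabilities for martingales*, Ann. Probab. 3 (1975).

[9] S. Glock, D. Kühn, A. Lo and D. Osthus, *The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$*, Mem. Amer. Math. Soc. 284 (2023).

[10] R. Graham and N. Sloane, *On additive bases and harmonious graphs*, SIAM J. Algebraic Discrete Methods 1 (1980).

[11] F. Joos, J. Kim, D. Kühn and D. Osthus, *Optimal packings of bounded degree trees*, J. Eur. Math. Soc. 21 (2019).

[12] J. Kahn, *A linear programming perspective on the Frankl–Rödl–Pippenger theorem*, Random Structures Algorithms 8 (1996).

[13] P. Keevash and K. Staden, *Ringel's tree packing conjecture in quasirandom graphs*, arXiv:2004.09947.

[14] C. McDiarmid, *On the method of bounded differences*, Surveys in Combinatorics, Cambridge Univ. Press, 1989.

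[15] R. Montgomery, *Spanning trees in random graphs*, Adv. Math. 356 (2019); see also arXiv:1405.6559, Lemma 2.8.

[16] R. Montgomery, A. Pokrovskiy and B. Sudakov, *A proof of Ringel's conjecture*, Geom. Funct. Anal. 31 (2021).

[17] A. Müyesser and A. Pokrovskiy, *On the Graham–Sloane harmonious labelling conjecture*, arXiv:2509.05280.

[18] A. Rosa, *On certain valuations of the vertices of a graph*, Theory of Graphs (Rome, 1966), Gordon and Breach, 1967.

[19] J. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).
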